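# A Paley-Wiener theorem for real spherical spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z=G/H$ be a unimodular real spherical space and $K\subset G$ a maximal compact subgroup. We determine which functions are Fourier transforms of $K$-finite test functions on $Z$. This was previously known for symmetric spaces.

**Contents**

1. Introduction
2. Notation
3. The Paley-Wiener space. Statement of the theorem
4. Estimates for Euler integrals
5. Wave packets
6. Residues and the Arthur-Campoli relations
7. The support of a wave packet
8. Multiplication by polynomials
9. Proof of Theorem 3.5
10. A sharp form of the support condition

## 1. Introduction

The theorem of Paley and Wiener recognizes the Fourier transform of a test function on $\mathbb R$ by two properties: it is entire of exponential type, and it decreases rapidly on the real line. We prove a theorem of this kind for every unimodular real spherical space $Z=G/H$. Thus $G$ and $H$ are the groups of real points of a connected reductive group over $\mathbb R$ and of an algebraic subgroup, $Z$ carries an invariant measure, and a minimal parabolic subgroup of $G$ has an open orbit in $Z$.

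For Riemannian symmetric spaces the Paley-Wiener theorem is due to Helgason and Gangolli (see [13, Ch. IV]). For $K$-finite functions on the group it is due to Campoli [8] in rank one and to Arthur [1] in general, and Delorme [10] later removed the $K$-finiteness. Van den Ban and Schlichtkrull [6] proved it for $K$-finite functions on all reductive symmetric spaces.

Since then much of the $L^2$-theory has been extended to real spherical spaces [12], [16], [18]. This class also contains the triple space $\mathrm{SL}(2,\mathbb R)^3/\mathrm{SL}(2,\mathbb R)$, the Gross-Prasad spaces $\mathrm{SO}(p+1,q)\times \mathrm{SO}(p,q)/\mathrm{SO}(p,q)$, and many spaces with nonreductive $H$. Over $p$-adic fields, Delorme, Harinck and Sakellaridis [11] obtained Paley-Wiener theorems for a class of wavefront spherical varieties. Over $\mathbb R$ we know of no general theorem beyond [6]. Here we assume neither that $Z$ is wavefront or absolutely spherical, nor that $H$ is reductive.

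We work with the space $C_c^\infty(Z:\tau)$ of test functions $f:Z\to V_\tau$ satisfying $f(kz)=\tau(k)f(z)$, where $\tau$ is a finite dimensional unitary representation of $K$. The Fourier transform $\mathcal Ff$ is the integral of $f$ against the Eisenstein integrals attached to the open orbits. It is a meromorphic function with values in a finite dimensional space. Theorem 3.5 describes the image of $\mathcal F$ by three conditions: exponential type, rapid decrease in imaginary directions, and the *Arthur-Campoli relations*. The last are the linear relations which hold among Laurent coefficients of the Eisenstein integrals. Theorem 10.1 adds an exact correspondence between growth and support.

The idea that we take from [6] is the following. A residue involves only finitely many Laurent coefficients, and on these a function $\varphi$ satisfying the Arthur-Campoli relations cannot be distinguished from a Fourier transform. In [6] this is combined with series expansions on a dense open set and with induction of relations from smaller symmetric spaces. Neither tool is available for general $Z$. We turn the idea into a principle which needs neither (Theorem 6.3): *a linear identity between contour integrals which holds for all Fourier transforms also holds for $\varphi$.*

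The principle is applied to an inversion formula $\mathcal J\mathcal Ff=Df$, where $\mathcal J$ is a wave packet operator and $D$ a central differential operator. It first shows that the residues met in a Mellin-Barnes integral cancel, so that $\mathcal J\varphi$ has compact support. Next we remove $D$. An iterated commutator of $D$ with a polynomial on $Z$ is multiplication by a function $\delta$, and polynomials act on the Fourier side by difference operators. This produces a candidate for the preimage of $\varphi$ on the set $\delta\ne0$. The principle then shows that the candidate extends smoothly to $Z$ and has Fourier transform $\varphi$.

Like Arthur, and unlike [6], we use Plancherel theory. We need the Bernstein decomposition [12], the results of [16] on infinitesimal characters, and the description of the most continuous part of $L^2(Z)$ by Kuit and Sayag [18]. These are stated in Section 5. Other ingredients also have precedents. An operator with the role of $D$ appears in [4], and our contour shifts are a simple form of the residue calculus of [5]. Difference equations in the spectral parameter were obtained by tensoring with finite dimensional representations in [3], and were used for Fourier inversion by Cherednik [9]. The continuation of integrals by resolution of singularities is due to Atiyah [2] and to Bernstein and Gelfand.

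The theorem is stated in Section 3 and proved in Sections 4–9. Section 10 contains the sharp support condition.

## 2. Notation

Complex points are denoted by boldface letters. The variety $\mathbf Z=\mathbf G/\mathbf H$ is quasi-affine, because by unimodularity $\mathbf H^\circ$ is a normal subgroup of the stabilizer of a generator of $\bigwedge^{\rm top}\mathfrak h\subset\bigwedge\mathfrak g$. A *polynomial* on $Z$ is the restriction of a regular function on $\mathbf Z$. We let $G$ and $\mathfrak g$ act on functions by the left regular representation. Inner products come from a fixed invariant form on $\mathfrak g$, negative definite on $\mathfrak k$ and positive definite on $\mathfrak k^\perp$.

The local structure theorem ([15]; see [12, §2.1]) provides an Iwasawa decomposition $G=KAN$, a parabolic subgroup $Q=LU$ containing $P=MAN$, and representatives $z_w$, $w\in\mathcal W$, of the finitely many open $P$-orbits, with the following properties. The stabilizer of $z_w$ in $Q$ lies in $L$. It contains the normal subgroup $L_{\rm n}$ generated by the unipotent elements of $L$, and it meets $A$ in a group $\exp\mathfrak a_H$ independent of $w$. The orthocomplement $\mathfrak a_Z$ of $\mathfrak a_H$ in $\mathfrak a$ has centralizer $L$ and contains an element on which all roots of $\mathfrak u$ are positive. Finally, if $K_w$ is the stabilizer of $z_w$ in $K_L=K\cap L$, then
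$$U\times K_L/K_w\times\mathfrak a_Z\to Pz_w,\qquad (n,k,Y)\mapsto nk\exp(Y)z_w \tag{2.1}$$
is a diffeomorphism, and the open $\mathbf P$-orbit is likewise isomorphic to $\mathbf U\times\mathbf Lz_w$. We assume $r=\dim\mathfrak a_Z>0$, since otherwise $Z$ is a single $K$-orbit.

The union $Z_+$ of the open orbits is dense in $Z$. We identify $\mathfrak a_Z^*$ with the annihilator of $\mathfrak a_H$ in $\mathfrak a^*$. It contains the half sum $\rho$ of the roots of $\mathfrak u$, and the algebraic characters of $A$ form a lattice $\Xi$ in it. For $\lambda\in\mathfrak a_{Z,\mathbb C}^*$ put $a(z)^\lambda=e^{\lambda(Y)}$ in the coordinates (2.1), and $a(z)^\lambda=0$ off $Z_+$. Let $\mathcal P$ be the space of functions on $Z_+$ spanned by the products $1_{Pz_w}\,g\,a^\nu$, with $g$ a polynomial and $\nu\in\Xi$.

**Lemma 2.1.** (i) *There are a basis $\nu_1,\dots,\nu_r\in\Xi$ of $\mathfrak a_Z^*$ and polynomials $q_i\geq0$ with zero set $Z\setminus Z_+$, such that $q_i$ is a constant multiple of $a^{\nu_i}$ on each open orbit.*

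(ii) *The space $\mathcal P$ is stable under $\mathfrak g$ and locally finite under $Q$. Its subspace $\mathcal P^U$ is spanned by the functions $1_{Pz_w}\theta(k)e^{\nu(Y)}$, with $\nu\in\Xi$ and $\theta$ a $K_L$-finite function on $K_L/K_w$.*

*Proof.* The ideal of the complement of the open $\mathbf P$-orbit is nonzero. It therefore contains a nonzero finite dimensional real $M$-module of $N$-invariant functions of one $A$-weight. The sum $q$ of the squares of an orthonormal basis is a $\mathbf P$-eigenfunction, so its zero set is exactly that complement. Hence every regular function on the open orbit is a polynomial divided by a power of $q$. Each $\nu\in\Xi$ has a multiple which is the weight of a real $M$-invariant $\mathbf P$-eigenfunction on the open orbit. Squaring such functions and multiplying by powers of $q$ gives (i).

In (ii) it only needs to be shown that $1_{Pz_w}\theta$ belongs to $\mathcal P$. By the Stone-Weierstrass theorem, $\theta$ is the restriction to $K_Lz_w$ of a polynomial $g$. Write $g=\sum g_\nu$ with $g_\nu(\exp(Y)z)=e^{\nu(Y)}g_\nu(z)$ for $Y\in\mathfrak a$. Only the terms with $\nu\in\Xi$ are nonzero on $Lz_w$. If $\mathrm{pr}$ is the projection of the open orbit onto $\mathbf Lz_w$, then $\theta=\sum (g_\nu\circ\mathrm{pr})\,a^{-\nu}$ on $Pz_w$. $\square$

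Let $\Gamma$ be the interior of the set of $\eta\in\mathfrak a_Z^*$ for which $a^\eta$ is locally bounded on $Z$. It is a convex cone containing $\sum\mathbb R_{>0}\nu_i$. For $\eta\in\Gamma$ the function $a^\eta=a^{\eta-\epsilon\nu_1}a^{\epsilon\nu_1}$ is continuous on $Z$.

Put ${}^\circ\mathcal C=\bigoplus_w V_\tau^{K_w}$, and let $\mathrm{pr}_w:V_\tau\to V_\tau^{K_w}\subset{}^\circ\mathcal C$ be the orthogonal projection. Define $\Psi_\lambda(z)=a(z)^{\lambda+\rho}\,\mathrm{pr}_w\circ\tau(k)^{-1}$ in the coordinates (2.1). For $\operatorname{Re}\lambda+\rho\in\Gamma$, the *dual Eisenstein integral* and the *Fourier transform* of $f\in C_c^\infty(Z:\tau)$ are
$$E^*(\lambda:z)=\int_K\Psi_\lambda(kz)\tau(k)\,dk,\qquad \mathcal Ff(\lambda)=\int_Z E^*(\lambda:z)f(z)\,dz=\int_Z\Psi_\lambda f\,dz. \tag{2.2}$$
With suitable Haar measures,
$$\mathcal Ff(\lambda)_w=\int_{\mathfrak a_Z}e^{(\lambda-\rho)(Y)}\int_Uf(n\exp(Y)z_w)\,dn\,dY. \tag{2.3}$$

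Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak m$ and put $\mathfrak j=\mathfrak a+i\mathfrak t$. Let $W$ be the Weyl group of $(\mathfrak g_{\mathbb C},\mathfrak j_{\mathbb C})$, and $\gamma$ the Harish-Chandra isomorphism from the center $\mathcal Z(\mathfrak g)$ of $\mathcal U(\mathfrak g)$ onto the $W$-invariant polynomials on $\mathfrak j_{\mathbb C}^*$. We decompose ${}^\circ\mathcal C$ into *blocks* ${}^\circ\mathcal C_{\xi,w}$, consisting of the $K_w$-fixed vectors of $K_L$-type $\xi^\vee$. Since $\Psi_\lambda$ is invariant under $UL_{\rm n}$, we have
$$\mathcal F(Df)=\hat D\,\mathcal Ff,\qquad \hat D(\lambda)=\gamma(D)(\Lambda_\xi+\lambda)\ \text{ on }{}^\circ\mathcal C_{\xi,w}, \tag{2.4}$$
for $D\in\mathcal Z(\mathfrak g)$. Here $\Lambda_\xi\in\mathfrak j^*$ is real and orthogonal to $\mathfrak a_Z^*$. We denote by $\Delta$ the Casimir element, shifted so that $\hat\Delta(\lambda)=\langle\lambda,\lambda\rangle+|\Lambda_\xi|^2$.

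To measure supports, realize $\mathbf Z$ as an orbit in a representation defined over $\mathbb R$, with a $K$-invariant norm. Let $q_\infty\ge0$ be a $K$-invariant polynomial whose real zeros in the orbit closure are the boundary points. Then $x(z)=(z,1/q_\infty(z))$ is a closed embedding of $Z$, and
$$\varpi(z)=1+|x(z)|^2$$
is a proper $K$-invariant rational function. By the Łojasiewicz inequality, every locally bounded semialgebraic function on $Z$ is $O(\varpi^k)$ for some $k$. In particular we can write $z=gH$ with $\|g\|\le C\varpi(z)^k$, where $\|\cdot\|\ge 2$ is an algebraic norm on $G$. We denote by $C_R^\infty(Z:\tau)$ the subspace of functions supported in $\{\log\varpi\le R\}$.

## 3. The Paley-Wiener space. Statement of the theorem

Let $V$ be a Euclidean space. A *denominator* on $V$ is a finite product $\sigma=\prod_j\sin\pi\ell_j$, where the $\ell_j$ are nonconstant real affine functions. If a lattice is given in $V$, we call $\sigma$ *rational* when the linear parts of the $\ell_j$ are rational. For a meromorphic function $\varphi$ on $V_{\mathbb C}$ such that $\sigma\varphi$ is entire, put
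$$|\varphi|_\sigma(\zeta)=|\sigma(\zeta)\varphi(\zeta)|\prod_j\cosh(\pi\operatorname{Im}\ell_j(\zeta))^{-1}.$$
At a fixed distance from the zeros of $\sigma$ this is comparable with $|\varphi(\zeta)|$.

A *tube* is a set $\omega+iV$ with $\omega\subset V$ compact. Let $\mathcal S(V,\sigma)$ be the Fréchet space of those $\varphi$ for which $\sigma\varphi$ is entire and $(1+|\zeta|)^n|\varphi|_\sigma$ is bounded on every tube, for every $n$. We say that $\varphi$ has *type* $R$ if $e^{-R|\zeta|}|\varphi|_\sigma$ is bounded on $V_{\mathbb C}$. We call $\varphi$ *tame* if, for some rational $\sigma$, it has finite type and $|\varphi|_\sigma$ has polynomial growth on each tube.

For a polynomial $q\neq0$ and a holomorphic function $g$ there is the standard inequality
$$|g(\zeta)|\le C_q\sup_{|\zeta'-\zeta|\le1}|q(\zeta')g(\zeta')|. \tag{3.1}$$
It shows that all these growth conditions survive a division by $q$ which creates no new poles.

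**Lemma 3.1.** *There is a rational denominator $\sigma$ on $\mathfrak a_Z^*$ such that $\sigma(\lambda)E^*(\lambda:z)$ extends to a smooth function on $\mathfrak a_{Z,\mathbb C}^*\times Z$, entire in $\lambda$, with the following properties.*

(i) *For each $X\in\mathcal U(\mathfrak g)$ and each tube there are $C,k$ such that $|XE^*(\cdot:z)|_\sigma(\lambda)\le C(1+|\lambda|)^k\varpi(z)^k$ on the tube.*

(ii) *There is $C$ such that $|E^*(\cdot:z)|_\sigma(\lambda)\le (C\varpi(z))^{C(1+|\lambda|)}$ for all $\lambda$ and $z$.*

The proof is given in Section 4. We fix such a $\sigma$. After multiplying it by finitely many of its translates, we may assume that it is $\Xi$-periodic. We write
$$\mathcal S=\mathcal S(\mathfrak a_Z^*,\sigma)\otimes{}^\circ\mathcal C .$$

**Definition 3.2.** A *Laurent functional* is a finite linear combination of derivatives of components of $\sigma\varphi$, evaluated at real points. It is an *Arthur-Campoli functional* if it vanishes on $E^*(\cdot:z)e$ for all $z\in Z$ and $e\in V_\tau$. The common kernel in $\mathcal S$ of the Arthur-Campoli functionals is denoted $\mathcal S_{\rm AC}$.

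The next lemma corresponds to [6, Lemmas 3.8, 7.1].

**Lemma 3.3.** *A Laurent functional is an Arthur-Campoli functional if and only if it vanishes on all $\mathcal Ff$. A function $\varphi\in\mathcal S$ lies in $\mathcal S_{\rm AC}$ if and only if, for every finite set $S\subset\mathfrak a_Z^*$ and every $k$, there is $f\in C_c^\infty(Z:\tau)$ such that $\sigma\varphi-\sigma\mathcal Ff$ vanishes to order $k$ on $S$.*

*Proof.* The functional can be applied under the integral sign in (2.2). Since $E^*(\lambda:kz)=E^*(\lambda:z)\tau(k)^{-1}$, the integral is unchanged when an arbitrary $V_\tau$-valued test function is replaced by its $\tau$-spherical average. This gives the first statement. The $k$-jets on $S$ of the functions $\sigma\mathcal Ff$ form a subspace of a finite dimensional space. It is the common kernel of its annihilator, and the second statement follows. $\square$

By (2.4), $\mathcal S_{\rm AC}$ is stable under each $\hat D$. It is also stable under $e^{t\hat\Delta}$ for $t>0$, since on a finite set this function agrees to any given order with a polynomial in $\hat\Delta$.

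**Definition 3.4.** Let $\mathrm{PW}_R(Z:\tau)$ be the space of $\varphi\in\mathcal S_{\rm AC}$ of type $R$. It is a Fréchet space for the seminorms of $\mathcal S$ together with $\sup e^{-R|\lambda|}|\varphi|_\sigma$. The *Paley-Wiener space* $\mathrm{PW}(Z:\tau)$ is the union of these spaces over $R>0$, with the inductive limit topology.

**Theorem 3.5.** *The map $\mathcal F:C_c^\infty(Z:\tau)\to\mathrm{PW}(Z:\tau)$ is an isomorphism of topological vector spaces. There is a constant $c$ such that for all $R>0$ it restricts to continuous maps*
$$\mathcal F:C_R^\infty(Z:\tau)\to\mathrm{PW}_{c(1+R)}(Z:\tau),\qquad \mathcal F^{-1}:\mathrm{PW}_R(Z:\tau)\to C^\infty_{c(1+R)}(Z:\tau).$$

It follows that $\mathrm{PW}(Z:\tau)$ is independent of the choice of $\sigma$, and that its elements also satisfy the analogous relations at nonreal points. One half of the theorem is easy.

**Lemma 3.6.** *For some $c$, $\mathcal F$ maps $C_R^\infty(Z:\tau)$ continuously into $\mathrm{PW}_{c(1+R)}(Z:\tau)$ for all $R$.*

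*Proof.* Lemma 3.1(ii) gives the type. Lemma 3.1(i) gives polynomial growth on each tube, of a degree independent of $f$. Applied to $\Delta^nf$ this yields rapid decrease, because $\hat\Delta(\lambda)^{-1}=O(|\lambda|^{-2})$ at infinity in a tube. The relations hold by Lemma 3.3. $\square$

## 4. Estimates for Euler integrals

Let $\mathcal Y$ be a compact real analytic manifold with a positive analytic density $dy$ and a fixed complexification. Let $f_1,\dots,f_n$ be quotients of real analytic functions, none of which vanishes on an open set. Let $\Omega$ be a union of components of the set where all the numerators and denominators are nonzero. Let $e_1,\dots,e_n$ be real affine functions on $V$ with rational linear parts; constants are allowed. We assume that
$$I(\zeta,b)=\int_\Omega\prod_i|f_i|^{e_i(\zeta)}\,b\,dy$$
converges for $b=1$ and all $\zeta$ in some nonempty open subset of $V$.

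**Lemma 4.1.** *There is a rational denominator $\sigma'$ such that $\sigma'I(\cdot,b)$ is entire for all $b\in C^\infty(\mathcal Y)$, and the following hold.*

(i) *On each tube, $|I(\cdot,b)|_{\sigma'}(\zeta)\le C(1+|\zeta|)^k\|b\|_{C^k}$ for some $C,k$.*

(ii) *There is $C$ such that $|I(\cdot,b)|_{\sigma'}(\zeta)\le(C/\epsilon)^{C(1+|\zeta|)}$, whenever $0<\epsilon\le 1$ and $b$ is holomorphic and bounded by $1$ on the complex $\epsilon$-neighborhood of $\mathcal Y$.*

*Proof.* By resolution of singularities (see [2]) we may pass to a compact manifold covered by finitely many cubes $|t_j|<1$, in which the numerators, the denominators and the density are monomials times analytic units. In each cube $\Omega$ is, up to a null set, a union of orthants. For each $N\geq 1$ there is a partition of unity subordinate to this cover whose members satisfy $|\partial^\alpha\chi_N|\le(CN)^{|\alpha|}$ for $|\alpha|\le N\dim\mathcal Y$; see [14, §1.4 and §8.4]. Hence $I$ is a finite sum of integrals
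$$\int_{t>0}\prod_jt_j^{\ell_j(\zeta)}\,B(\zeta,t)\,\chi_N(t)\,dt,$$
where the $\ell_j$ are affine with rational linear parts, and $B$ is $b$ times a product of powers of units.

The constant $\ell_j$ exceed $-1$, by the assumed convergence. In each of the other variables we integrate by parts $N$ times. This raises $\ell_j$ by $N$, differentiates $B\chi_N$, and divides by $\prod_{k=1}^N(\ell_j+k)$. With $N$ fixed and large we obtain the continuation and (i), where $\sigma'$ is the product of all $\sin\pi\ell_j$ with $\ell_j$ nonconstant.

For (ii) choose $N$ comparable with $1+|\zeta|$ and larger than all $|\ell_j(\zeta)|$. Cauchy's inequalities give $|\partial^\alpha(B\chi_N)|\le C^{1+|\zeta|}(CN/\epsilon)^{|\alpha|}$. On the other hand,
$$\prod_{k=1}^N|\ell_j+k|\ge 2^{1-N}(N-1)!\,\min\bigl(1,\operatorname{dist}(\ell_j,\mathbb Z)\bigr).$$
The factors $N^N$ cancel, and (ii) follows. $\square$

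*Proof of Lemma 3.1.* Write $z=gH$ with $\|g\|\le C\varpi(z)^k$, and substitute $kg\in NAk'$ in (2.2). This gives
$$E^*(\lambda:z)=\int_K\Psi_\lambda(k'H)\,e^{(\lambda+\rho)(h(k',g))}\,b(k',g)\,dk',$$
where $h$ and $b$ are analytic. They are built from Iwasawa projections, which are computed by the Gram-Schmidt process in a faithful representation. Hence each of their derivatives is bounded by a power of $\|g\|$. For the same reason they extend holomorphically in $k'$ to a neighborhood of width $\|g\|^{-C}$, on which $|h|\le C\log\|g\|$ and $|b|\le\|g\|^C$.

By Lemma 2.1, the entries of $\Psi_\lambda$ are linear combinations of functions $1_{Pz_w}\,g'\prod q_i^{e_i(\lambda)}$ with $g'$ a real polynomial. Since $G=PK$, the functions $q_i(k'H)$ vanish on no open subset of $K$. After splitting the integral according to the sign of $g'$, we apply Lemma 4.1 with $\mathcal Y=K$. $\square$

The map $\kappa(z)=(x(z),1)/\varpi(z)$ is rational, bounded, injective and $K$-equivariant. Let $\mathcal B$ be the space of $\tau$-spherical functions on $Z$ which are polynomials in $\kappa$.

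**Lemma 4.2.** *Let $b\in\mathcal B$. The integral*
$$G_b(\lambda,s)=\int_ZE^*(\lambda:z)\,b(z)\,\varpi(z)^s\,dz,$$
*defined for $\lambda$ in a tube and $\operatorname{Re}s$ sufficiently negative, extends to a tame function on $(\mathfrak a_Z^*\times\mathbb R)_{\mathbb C}$. Its denominator and type can be chosen independently of $b$.*

*Proof.* The convergence follows from Lemma 3.1(i). For $\operatorname{Re}\lambda+\rho\in\Gamma$ the integral equals $\int_Z\Psi_\lambda b\,\varpi^s dz$. Let $\mathbf Z'\subset\mathbf Z$ be the Zariski open set where $\kappa$ is regular. Choose a smooth projective completion of $\mathbf Z'$ over $\mathbb R$ on which $\kappa$ extends to a morphism into projective space, and let $\mathcal Y$ be its set of real points. Since $\kappa$ is bounded on the dense subset $\mathbf Z'(\mathbb R)$, it is analytic on $\mathcal Y$. Thus all $b\in\mathcal B$ extend to one complex neighborhood of $\mathcal Y$.

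The functions $q_i$ and $\varpi$ are rational on $\mathcal Y$. The measure $dz$ is $dy$ times a constant power of the absolute value of a quotient of analytic functions. Each $Pz_w$ is a union of components of the real points of a Zariski open set. Hence Lemma 4.1 applies. $\square$

## 5. Wave packets

In this section we derive an inversion formula from Plancherel theory. We first state the results that are used.

Delorme, Knop, Krötz and Schlichtkrull [12] attach to each set $I$ of spherical roots finitely many unimodular real spherical spaces $Z_I$, with the same $Q$ and $\mathfrak a_Z$. They construct a bounded equivariant surjection onto $L^2(Z)$ from the sum of the twisted discrete spectra of the $Z_I$. The terms with $I=\emptyset$ give the most continuous part $L^2_{\rm mc}(Z)$. We write $f_{\rm mc}$ for the projection of $f$ onto it.

For the other terms we use two facts from [16, Thm. 1.1, Lemma 3.1, (3.3)]. Let $\pi$ be in the twisted discrete series of $Z_I$, where $I\neq\emptyset$.

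(a) The real part of the infinitesimal character of $\pi$ lies in a fixed lattice in $\mathfrak j^*$.

(b) The Harish-Chandra module of $\pi$ embeds in $\operatorname{Ind}_{\bar Q}^G(\xi\otimes\lambda\otimes1)$, with $\xi$ finite dimensional and unitary, $\lambda\in\mathfrak a_{Z,\mathbb C}^*$, and $\operatorname{Re}\lambda\ne0$.

Now let $Q=M_QA_QU$ be the Langlands decomposition, and let $\xi$ be an irreducible finite dimensional unitary representation of $M_Q=K_LL_{\rm n}$. It is trivial on $L_{\rm n}$, and we identify it with its restriction to $K_L$. Let $\mathcal M(\xi,\lambda)$ be the space of $H$-fixed distribution vectors of $\pi_{\xi,\lambda}=\operatorname{Ind}_Q^G(\xi\otimes\lambda\otimes1)$. We view them as $V_\xi$-valued distributions $T$ on $Z$ with $T(nma\,z)=a^{\lambda+\rho}\xi(m)T(z)$. Evaluation at the points $z_w$ gives a map
$$\mathrm{ev}:\mathcal M(\xi,\lambda)\to V(\xi)=\bigoplus_wV_\xi^{K_w},$$
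whose kernel consists of the $T$ that vanish on $Z_+$. It has a right inverse $j(\xi,\lambda)$, given for $\operatorname{Re}\lambda+\rho\in\Gamma$ by extension by zero from $Z_+$, and in general by meromorphic continuation (Lemma 4.1).

Let $\mathcal N$ be the group of elements of $K$ normalizing $\mathfrak a$ and $\mathfrak a_H$. For $v\in\mathcal N$ let $I_v:\pi_{\xi,\lambda}\to\pi_{v\xi,v\lambda}$ be the standard intertwining operator. For generic imaginary $\lambda$ let $I_v^\circ$ be a unitary multiple of it.

Let $\mu_\xi(\lambda)^{-1}$ be the scalar obtained by composing the standard intertwining operators from $Q$ to $\bar Q$ and back. Then $\mu_{v\xi}(v\lambda)=\mu_\xi(\lambda)$, and $\mu_\xi>0$ almost everywhere on $i\mathfrak a_Z^*$. The function $\mu_\xi$ is tame. Indeed, by embedding $\pi_{\xi,\lambda}$ in a minimal principal series one writes $\mu_\xi$ as a product of rank one Plancherel densities, indexed by the indivisible roots $\alpha$ of $\mathfrak u$. Each is a polynomial times $1$, a tangent or a cotangent, in a real translate of $\lambda(\alpha^\vee)$; see [21, §10.5].

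The following is the main result of Kuit and Sayag ([18, §1.2]; see [18, §6 and §8.7] for the normalization). We state it for induction from $Q$, with their normalization written out as a norm on $\mathcal M(\xi,\lambda)$.

**Theorem 5.1** ([18]). *There is a finite set $\mathcal V\subset\mathcal N$ such that for each $\xi$ and almost all $\lambda\in i\mathfrak a_Z^*$ the map*
$$\mathcal M(\xi,\lambda)\to\bigoplus_{v\in\mathcal V}V(v\xi),\qquad T\mapsto(\mathrm{ev}\,I_v^\circ T)_v \tag{5.1}$$
*is bijective. Put $\|T\|^2=\mu_\xi(\lambda)^{-1}\sum_v\|\mathrm{ev}\,I_v^\circ T\|^2$, where the inner product on each $V_\xi^{K_w}$ is scaled by a suitable positive constant. Then for $f\in C_c^\infty(Z)$,*
$$\|f_{\rm mc}\|^2=\sum_\xi\int_{i\mathfrak a_Z^*}\sum_i\|\pi_{\xi,\lambda}(f)T_i\|^2\,d\lambda,$$
*where $(T_i)$ is an orthonormal basis of $\mathcal M(\xi,\lambda)$.*

In general this formula involves distributions supported off $Z_+$. We show that the open orbits suffice. For a $p$-adic counterpart see [20, §15].

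**Lemma 5.2.** *Let $\mathbf m(\lambda)$ act on each block ${}^\circ\mathcal C_{\xi,w}$ by a suitable positive multiple of $\mu_\xi(\lambda)$. Then for $f,g\in C_c^\infty(Z:\tau)$,*
$$\langle f_{\rm mc},g_{\rm mc}\rangle=\int_{i\mathfrak a_Z^*}\langle\mathbf m\,\mathcal Ff,\mathcal Fg\rangle\,d\lambda. \tag{5.2}$$

*Proof.* Let $\lambda$ be imaginary and generic, $T\in\mathcal M(\xi,\lambda)$ and $v\in\mathcal N$. For $n\ge 1$ we have $q_1^nT\in\mathcal M(\xi,\lambda+n\nu_1)$. We claim that
$$\mathrm{ev}\,I_vT=0\quad\Longrightarrow\quad\mathrm{ev}\,I_v(q_1^nT)=0. \tag{5.3}$$
Write $q_1^n(gH)=e^*(ge)$, where $e$ is an $H$-fixed vector in a finite dimensional $G$-module $F$ and $e^*$ is a $Q$-eigenfunctional. Multiplication by matrix coefficients of $e^*$ is a $G$-map $\Pi:\pi_{\xi,\lambda}\otimes F\to\pi_{\xi,\lambda+n\nu_1}$, and $q_1^nT=\Pi(T\otimes e)$.

The operator $\Pi'=I_v\Pi(I_v^{-1}\otimes1)$ intertwines two representations induced from finite dimensional $Q$-modules, all of whose $A$-weights have imaginary part $v\operatorname{Im}\lambda$. By Bruhat's theory, a double coset $Qv'Q$ can be open in the support of its kernel only if the Weyl group element $v'$ fixes $v\operatorname{Im}\lambda$. As $\lambda$ is generic, this forces $v'\in L$. Hence $\Pi'$ is a differential operator. Since $I_v(q_1^nT)=\Pi'(I_vT\otimes e)$, the claim follows.

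Next let $v\in\mathcal V$ and $x\in V(v\xi)$. Let $T$ correspond under (5.1) to $x$, placed in the summand with index $v$, and put $T'=I_v^\circ T$. Then $\mathrm{ev}\,T'=x$, and $\mathrm{ev}\,I_{v'v^{-1}}T'=0$ for all $v'\ne v$ in $\mathcal V$. The distribution $T'-j(v\xi,v\lambda)x$ has finite order and is supported in the zero set of $q_1$. Hence $q_1^nT'=j(v\xi,v\lambda+n\nu_1)x_n$ for large $n$, where $x_n$ has the components $q_1(z_w)^nx_w$.

By (5.3), the meromorphic function $\mathrm{ev}\circ I_{v'v^{-1}}\circ j(v\xi,\cdot)$ therefore vanishes on a set of positive measure in $n\nu_1+i\mathfrak a_Z^*$, for some $n$. So it vanishes identically. The injectivity of (5.1) now gives $T'=j(v\xi,v\lambda)x$.

Thus the vectors $\mu_\xi(\lambda)^{1/2}(I_v^\circ)^{-1}j(v\xi,v\lambda)x$ form an orthonormal basis of $\mathcal M(\xi,\lambda)$, when $v$ runs through $\mathcal V$ and $x$ through an orthonormal basis of $V(v\xi)$. We insert this basis in Theorem 5.1 and take $(v\xi,v\lambda)$ as new variables. The result is
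$$\|f_{\rm mc}\|^2=|\mathcal V|\sum_\xi\int_{i\mathfrak a_Z^*}\mu_\xi(\lambda)\sum_x\|\pi_{\xi,\lambda}(f)j(\xi,\lambda)x\|^2\,d\lambda .$$
Apply this to the components of a $\tau$-spherical $f$ and add. By (2.3) and Schur orthogonality on $K_L$, the sum over an orthonormal basis of $V_\xi^{K_w}$ is a positive constant times the squared norm of the component of $\mathcal Ff(\lambda)$ in ${}^\circ\mathcal C_{\xi,w}$. Polarization gives (5.2). $\square$

**Lemma 5.3.** *There is $D\in\mathcal Z(\mathfrak g)$ with the following properties.*

(i) *$Df=(Df)_{\rm mc}$ for all $f\in C_c^\infty(Z:\tau)$.*

(ii) *The function $\sigma(\lambda)^{-1}\sigma(-\lambda)^{-1}\mathbf m(\lambda)\hat D(\lambda)$ is holomorphic for $\operatorname{Re}\lambda$ near $0$.*

(iii) *The part of highest degree of $\gamma(D)$ does not vanish identically on $\mathfrak a_Z^*$.*

*Proof.* Consider the representations $\pi$ as in (a), (b) which contain a $K$-type of $\tau^\vee$. The real parts of their infinitesimal characters are bounded. Indeed, the Langlands data of $\pi$ involve one of finitely many discrete series, and the real part of the continuous parameter is bounded because $\pi$ is unitary [7, IV.5.2]. By (a), only finitely many real parts occur.

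By (b), the infinitesimal character of $\pi$ is $\Lambda+\lambda$, with $\Lambda$ real and orthogonal to $\mathfrak a_Z^*$. Since $\pi$ is its own Hermitian dual, $v(\Lambda+\lambda)=\Lambda-\bar\lambda$ for some $v\in W$. In particular $v$ fixes $\operatorname{Im}\lambda$. It cannot fix all of $\mathfrak a_Z^*$, for then projection onto $\mathfrak a_Z^*$ would give $\operatorname{Re}\lambda=0$. So up to conjugacy these infinitesimal characters lie in the complexifications of finitely many affine subspaces of $\mathfrak j^*$, each of dimension less than $r$.

Add to this list the subspaces $\Lambda_\xi+E$, where $E$ is a polar hyperplane through $0$ of $\sigma(\lambda)^{-1}\sigma(-\lambda)^{-1}\mathbf m(\lambda)$. For each subspace in the list choose a real affine function vanishing on it, whose linear part is nonzero on every $v\mathfrak a_Z^*$, $v\in W$. This is possible for reasons of dimension. Let $\gamma(D)$ be a high power of the product of all $W$-conjugates of these functions. Then (ii) and (iii) hold. Moreover, $D$ annihilates the relevant $K$-isotypic parts of the twisted discrete spectra with $I\ne\emptyset$, and hence those of $L^2_{\rm mc}(Z)^\perp$. This gives (i). $\square$

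We fix $D$. The *wave packet* of $\varphi\in\mathcal S$ is
$$\mathcal J\varphi(z)=\int_{\eta_0+i\mathfrak a_Z^*}E^*(-\bar\lambda:z)^*\,\mathbf m(\lambda)\hat D(\lambda)\varphi(\lambda)\,d\lambda, \tag{5.4}$$
where $\eta_0\in\mathfrak a_Z^*$ is generic and close to $0$. By Lemma 5.3(ii) one obtains the same value with $\eta_0=0$. By Lemma 3.1(i), $\mathcal J\varphi$ is smooth and $\tau$-spherical, and $|\mathcal J\varphi|$ is bounded by $\varpi^k$ times a seminorm of $\varphi$, for a fixed $k$. Lemmas 5.2 and 5.3(i) give
$$\mathcal J\mathcal Ff=Df,\qquad f\in C_c^\infty(Z:\tau). \tag{5.5}$$

## 6. Residues and the Arthur-Campoli relations

Let $V$ be a Euclidean space with a denominator $\sigma_V$, and let $E\subset V$ be an affine subspace with direction $E_0$. The definitions of Section 3 apply to $E$ as well.

**Definition 6.1.** A *transversal operator* along $E$ is a continuous linear map $\mathcal R:\mathcal S(V,\sigma_V)\to\mathcal S(E,\sigma_E)$, for some denominator $\sigma_E$, of the form
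$$\sigma_E\,\mathcal R\varphi=\sum_\alpha c_\alpha\,\partial^\alpha(\sigma_V\varphi)|_{E_{\mathbb C}}.$$
Here the sum is finite, the $c_\alpha$ are entire on $E_{\mathbb C}$, and the derivatives are normal to $E$. A *residual functional* is a finite sum of functionals
$$\varphi\mapsto\int_{\eta+iE_0}\mathcal R\varphi,\qquad \eta\in E,\quad\sigma_E(\eta)\ne0 .$$
On $\mathcal S$, a residual functional is a sum of residual functionals of the components.

Residual functionals are continuous, and composites of transversal operators are transversal. If $x$ denotes orthonormal coordinates normal to $E$ and vanishing on it, then Taylor's formula gives
$$\mathcal R(p\varphi)=\sum_\beta\partial^\beta p|_{E_{\mathbb C}}\;\mathcal R(x^\beta\varphi)/\beta! \tag{6.1}$$
for every entire function $p$ with $p\varphi\in\mathcal S(V,\sigma_V)$.

There are two basic examples. The first, with $E=V$, is multiplication by a function $\psi$ such that $|\psi|_{\sigma'}$ has polynomial growth on tubes, for some $\sigma'$. The second is the residue $\operatorname{Res}_{E'}$ along a polar hyperplane $E'$, taken in the normal variable. Its denominator is a product of powers of those $\sin\pi\ell_j$ which are nonconstant on $E'$, and it is continuous by Cauchy's inequalities.

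Let $\eta,\eta'\in E$ be points where $\sigma_E\neq0$. Moving from $\eta$ to $\eta'$ along a generic path, we obtain from Cauchy's theorem
$$\int_{\eta+iE_0}\psi=\int_{\eta'+iE_0}\psi+\sum_{E'}c_{E'}\int_{\eta_{E'}+iE_0'}\operatorname{Res}_{E'}\psi,\qquad\psi\in\mathcal S(E,\sigma_E). \tag{6.2}$$
The sum runs over the finitely many crossings of polar hyperplanes, and its data are independent of $\psi$.

**Lemma 6.2.** *For $f\in C_c^\infty(Z:\tau)$ and $t>0$, the function $e^{t\hat\Delta}\mathcal Ff$ lies in the closure of $\mathcal F(C_c^\infty(Z:\tau))$ in $\mathcal S$.*

*Proof.* The function $f$ is the integral over $H$ of a $\tau$-spherical test function on $G$. The latter is a section of a vector bundle over the complete Riemannian manifold $K\backslash G$, on which $\Delta$ acts as a Laplace type operator. The wave equation for this operator has finite propagation speed. Integrating its solution over $H$, we obtain $f_s\in C_c^\infty(Z:\tau)$ with $\partial_s^2f_s=\Delta f_s$, $f_0=f$ and $\partial_sf_s|_{s=0}=0$.

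By (2.4), $\mathcal Ff_s=\cosh(s\hat\Delta^{1/2})\mathcal Ff$. The multiplier is $O(e^{C|s|})$ on each tube. Hence
$$e^{t\hat\Delta}\mathcal Ff=(4\pi t)^{-1/2}\int_{\mathbb R}e^{-s^2/4t}\,\mathcal Ff_s\,ds,$$
with convergence in $\mathcal S$. $\square$

The next theorem is the main tool of the paper.

**Theorem 6.3.** *A residual functional on $\mathcal S$ which vanishes on $\mathcal F(C_c^\infty(Z:\tau))$ vanishes on $\mathcal S_{\rm AC}$.*

*Proof.* Let $\mathcal L$ be the functional. For a polynomial $p$ on $\mathfrak j_{\mathbb C}^*$ define $D_p\in\mathcal Z(\mathfrak g)$ by $\gamma(D_p)=\sum_{v\in W}p\circ v$. By (2.4), $\mathcal L(\hat D_p\psi)$ is for $\psi\in\mathcal S$ a finite sum of terms
$$\int_{\eta+iE_0}\mathcal R\bigl((p\circ\iota)\,\psi_l\bigr).$$
Here $\psi_l$ is a component of $\psi$, and $\iota$ is one of the isometric embeddings $\lambda\mapsto v(\Lambda_\xi+\lambda)$ of $\mathfrak a_Z^*$ into $\mathfrak j^*$.

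We can arrange that terms with the same subspace $\iota(E)$ have the same point $\iota(\eta)$. To do so, apply (6.2) to the terms for which $\dim E$ is largest. This adds only terms of smaller dimension, and we continue downwards. None of the choices depends on $p$ or $\psi$. By (6.1) we arrive at
$$\mathcal L(\hat D_p\psi)=\sum_F\int_{\eta_F+iF_0}\sum_\beta\partial^\beta p\cdot h_{F,\beta}[\psi]. \tag{6.3}$$
Here $F$ runs through finitely many distinct affine subspaces of $\mathfrak j^*$, and the derivatives are normal to $F$. Each $h_{F,\beta}[\psi]$ is a finite sum of functions $(\mathcal R'\psi_l)\circ\iota^{-1}$ with $\mathcal R'$ transversal.

Let $\psi=e^{t\hat\Delta}\mathcal Ff$ with $t>0$. We claim that all $h_{F,\beta}[\psi]$ vanish. By Lemma 6.2, applied to $D_pf$, the left side of (6.3) is zero for all $p$. If the claim fails, choose $F$ maximal for inclusion among the subspaces carrying a nonzero term. Then choose $\beta$ of maximal length with $h_{F,\beta}[\psi]\ne0$.

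No other subspace carrying a nonzero term contains $F$. So there is a polynomial $p_0$ which vanishes to high order on each of them and is not identically zero on $F$. Take $p=p_0\,x^\beta p_1$, with $x$ the coordinates normal to $F$ and $p_1$ an arbitrary polynomial. Then (6.3) reduces to
$$\int_{\eta_F+iF_0}p_1\,p_0\,h_{F,\beta}[\psi]=0 .$$
By (6.1), $h_{F,\beta}[\psi]$ has Gaussian decay on the contour, and a function with such decay is determined by its moments. Hence $h_{F,\beta}[\psi]$ vanishes on the contour, and so identically. This contradiction proves the claim.

For a generic real point $\nu\in F$, the map $\varphi\mapsto h_{F,\beta}[e^{t\hat\Delta}\varphi](\nu)$ is a Laurent functional. By the claim and Lemma 3.3 it is an Arthur-Campoli functional. Thus if $\varphi\in\mathcal S_{\rm AC}$, all the meromorphic functions $h_{F,\beta}[e^{t\hat\Delta}\varphi]$ are zero. Taking $p=1$ in (6.3) we find $\mathcal L(e^{t\hat\Delta}\varphi)=0$. Finally, $e^{t\hat\Delta}\varphi\to\varphi$ in $\mathcal S$ as $t\to0$. $\square$

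## 7. The support of a wave packet

**Theorem 7.1.** *There is a constant $c$ such that $\mathcal J$ maps $\mathrm{PW}_R(Z:\tau)$ into $C^\infty_{c(1+R)}(Z:\tau)$ for all $R$.*

The proof uses a long contour shift, for which we need uniform control. Let $V=\mathfrak a_Z^*\times\mathbb R$, with last coordinate $s$, and let $\sigma_V$ be a rational denominator. It is periodic under a sublattice of finite index in $\Xi\times\mathbb Z$, whose elements we call *periods*. An *elementary functional* on $\mathcal S(V,\sigma_V)$ is a constant times $\Phi\mapsto\int_{\eta+iE_0}\mathcal R\Phi$, where $\mathcal R$ is a composite of residues. The direction $E_0$ is then rational. For a period $e$ write $I^e(\Phi)=I(\Phi(\cdot+e))$.

**Lemma 7.2.** *Let $I$ be an elementary functional. There are finitely many elementary functionals $I_j$, along subspaces $E_j$, and a constant $C$ with the following property. For each $n\ge1$, $I$ is a sum of at most $Cn^C$ terms $I_j^e$ with $|e|\le Cn$ and $s(e)\geq 0$, and in each term either $s(e)\ge n$ or $s$ is constant on $E_j$.*

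*Proof.* We use induction on the dimension of the subspace $E$ of $I$. If $s$ is constant on $E$ there is nothing to prove. Otherwise choose a period $e\in E_0$ with $s(e)\ge1$. Residues commute with translation by $e$, so $I^e$ is obtained from $I$ by replacing $\eta$ with $\eta+e$. By (6.2), $I=I^e+\sum I'$, with finitely many elementary functionals $I'$ of smaller dimension. Hence
$$I=I^{ne}+\sum_{k=0}^{n-1}\sum(I')^{ke},$$
and we apply the induction hypothesis to the $I'$. $\square$

*Proof of Theorem 7.1.* Fix $b\in\mathcal B$. For $t>0$ let $k_t(y)=(4\pi t)^{-1/2}e^{-y^2/4t}$. For $\varphi\in\mathcal S$ and $y\ge0$ put
$$N_t(\varphi,y)=\int_Z\langle\mathcal J\varphi(z),b(z)\rangle\,k_t(y-\log\varpi(z))\,dz .$$
We insert (5.4) and $k_t(y)=\frac1{2\pi i}\int_{s_0+i\mathbb R}e^{ts^2-sy}ds$, with $s_0$ generic and sufficiently negative. Then $N_t(\varphi,y)=I(\Phi)$, where $I$ is a multiple of the integral over $(\eta_0,s_0)+iV$, and
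$$\Phi(\lambda,s)=\bigl\langle\mathbf m(\lambda)\hat D(\lambda)\varphi(\lambda),\,G_b(-\bar\lambda,\bar s)\bigr\rangle\,e^{ts^2-sy}.$$
By Lemma 4.2, $\Phi\in\mathcal S(V,\sigma_V)$ for a rational $\sigma_V$ which is independent of $\varphi,b,t,y$.

Apply Lemma 7.2. The $I_j$ are bounded by a single seminorm, attached to a tube $\omega+iV$. We may assume that $\omega$ contains their base points, and we put $c_0=\max_\omega|s|$.

Fix $n$ and $t$. For fixed $\varphi$, a term $I_j^e(\Phi)$ with $s(e)\ge n$ is $O(e^{-(n-c_0)y})$ as $y\to\infty$. In each of the other terms, $E_j+e$ has the form $E\times\{s_*\}$. By (6.1) such a term is $e^{-s_*y}$ times a polynomial in $y$, whose coefficients are residual functionals of $\varphi$ along $E$. The terms of this second kind with $s_*<n-c_0$ therefore add up to a finite sum
$$\sum_{s_*<n-c_0}\ \sum_k e^{-s_*y}\,y^k\,\mathcal L_{s_*,k}(\varphi), \tag{7.1}$$
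where the $\mathcal L_{s_*,k}$ are residual functionals on $\mathcal S$.

If $\varphi=\mathcal Ff$, then $\mathcal J\varphi$ has compact support by (5.5), so $N_t(\varphi,y)$ decreases faster than every exponential. Comparison of growth rates shows that all $\mathcal L_{s_*,k}(\mathcal Ff)$ in (7.1) vanish. By Theorem 6.3, the sum (7.1) is zero for every $\varphi\in\mathcal S_{\rm AC}$.

All the remaining terms have $s(e)\ge n-2c_0$. Hence there is $C$, independent of $\varphi,b,t,y,n$, such that for $\varphi\in\mathcal S_{\rm AC}$
$$|N_t(\varphi,y)|\le Cn^C\sup\bigl\{(1+|\zeta|)^C|\Phi|_{\sigma_V}(\zeta)\ :\ |\operatorname{Re}\zeta|\le Cn,\ \operatorname{Re}s\ge n-3c_0\bigr\}, \tag{7.2}$$
where $\zeta=(\lambda,s)$.

Now let $\varphi\in\mathrm{PW}_R(Z:\tau)$. We apply (7.2) to $e^{t\hat\Delta}\varphi$, with $t=(1+R)/n$ and $n$ large. Since $\mathbf m$ and $G_b$ are tame,
$$(1+|\zeta|)^C|\Phi|_{\sigma_V}(\zeta)\le C_{\varphi,b}\exp\bigl(C_1(1+R)|\zeta|+t|\operatorname{Re}\zeta|^2-t|\operatorname{Im}\zeta|^2-y\operatorname{Re}s\bigr),$$
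where $C_1$ is independent of $\varphi$, $b$ and $R$. Moreover,
$$C_1(1+R)|\operatorname{Im}\zeta|-t|\operatorname{Im}\zeta|^2\le C_1^2(1+R)n/4 .$$
With $c=C_1C+C^2+C_1^2/4$ we obtain
$$|N_t(e^{t\hat\Delta}\varphi,y)|\le C'_{\varphi,b}\,n^C\,e^{3c_0y}\,e^{-n(y-c(1+R))}.$$
This tends to $0$ as $n\to\infty$, locally uniformly for $y>c(1+R)$.

Let $\chi$ be a test function on this half line. As $t\to0$, $\chi*k_t$ tends to $\chi$, and for each $k$ it is $O(e^{-ky})$ uniformly in $t\le1$. Integrating against $\chi$ and using dominated convergence, we find
$$\int_Z\chi(\log\varpi)\,\langle\mathcal J\varphi,b\rangle\,dz=0 .$$
This holds for all $b\in\mathcal B$, and so, by averaging over $K$, for all $V_\tau$-valued polynomials in $\kappa$. Since $\kappa$ is injective, the Weierstrass theorem gives $\chi(\log\varpi)\mathcal J\varphi=0$. $\square$

## 8. Multiplication by polynomials

In this section we prepare the removal of $D$ from (5.5).

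**Lemma 8.1.** *Let $\theta\in\mathcal P$. There are a nonzero product $q$ of real affine functions on $\mathfrak a_Z^*$, and finitely many polynomials $P_\nu$, $\nu\in\Xi$, with values in $\operatorname{Hom}({}^\circ\mathcal C,V_\tau)$, such that*
$$q(\lambda)\int_Za^{\lambda+\rho}\,\theta f\,dz=\sum_\nu P_\nu(\lambda)\,\mathcal Ff(\lambda+\nu) \tag{8.1}$$
*for all $f\in C_c^\infty(Z:\tau)$, when $\operatorname{Re}\lambda$ is sufficiently deep in the cone $\sum\mathbb R_{>0}\nu_i$.*

*Proof.* We first show that on $Z_+$ there is an identity
$$q(\lambda)\,a^\lambda\theta=\sum_kc_k(\lambda)\,X_k(a^\lambda\theta_k), \tag{8.2}$$
with $q$ of the stated form, polynomials $c_k$, elements $X_k\in\mathcal U(\mathfrak g)$, and $\theta_k\in\mathcal P^U$.

Let $F\subset\mathcal P$ be a finite dimensional $Q$-module containing $\theta$. Choose an element of $\mathfrak a_Z$ on which the roots of $\mathfrak u$ are positive, and let $F=\bigoplus F_c$ be the decomposition into its eigenspaces. Then $\mathfrak uF_c\subset F_{>c}$. We decompose each $F_c$ into irreducible $\mathfrak l$-modules. By descending induction on $c$, we may assume that $\theta$ lies in an irreducible summand $F'$ of $F_c$, and that (8.2) is known for the elements of $F_{>c}$.

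Modulo $\bar{\mathfrak u}\mathfrak u$, the element $\Delta$ lies in the center of $\mathcal U(\mathfrak l)$. For each summand $F''$, this central element acts on $a^\lambda F''$ by a real polynomial $\omega_{F''}(\lambda)$ with quadratic part $\langle\lambda,\lambda\rangle$. If $F''\subset F_{>c}$, then $F'$ and $F''$ have different $\mathfrak a_Z$-weights, so $\omega_{F'}-\omega_{F''}$ is a nonconstant affine function. Put
$$\Theta(\lambda)=\prod_{F''\subset F_{>c}}\bigl(\Delta-\omega_{F''}(\lambda)\bigr).$$
If $F''\subset F_{c'}$, its factor maps $a^\lambda F''$ into $\mathcal U(\mathfrak g)a^\lambda F_{>c'}$. Since $\Delta$ is central, it follows that $\Theta(\lambda)$ annihilates $a^\lambda F_{>c}$. Therefore $\mathfrak u$ annihilates $\Theta(\lambda)(a^\lambda\theta)$, and this function is $a^\lambda$ times a polynomial in $\lambda$ with coefficients in $\mathcal P^U$. On the other hand,
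$$\Theta(\lambda)(a^\lambda\theta)\equiv\prod_{F''}(\omega_{F'}-\omega_{F''})(\lambda)\;a^\lambda\theta\quad\text{modulo }\ \mathbb C[\lambda]\,\mathcal U(\mathfrak g)\,a^\lambda F_{>c}.$$
The induction hypothesis now gives (8.2).

Replace $\lambda$ by $\lambda+\rho$. By Lemma 2.1 we may assume that $\theta_k=1_{Pz_w}\theta'a^\nu$, with $\theta'$ a $K_L$-finite function. For $\operatorname{Re}\lambda$ deep in the cone, $a^{\lambda+\rho}\theta_k$ extends by zero to a function on $Z$ with as many derivatives as we need. We can then move $X_k$ onto $f$. The function $a^{\lambda+\rho}\theta_k$ is $N$-invariant and an eigenfunction of $A$, and $f$ is $\tau$-spherical. Since $\mathcal U(\mathfrak g)=\mathfrak n\,\mathcal U(\mathfrak g)+\mathcal U(\mathfrak a)\mathcal U(\mathfrak k)$, the result is an $\operatorname{End}(V_\tau)$-valued polynomial in $\lambda$, applied to
$$\int_Za^{\lambda+\rho}\theta_kf\,dz=\int_{K_L}\theta'(k)\tau(k)\,dk\ \mathcal Ff(\lambda+\nu)_w .$$
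This proves (8.1). $\square$

Let $u$ be a $K$-invariant polynomial on $Z$. The entries of $u\Psi_\lambda$ have the form $a^{\lambda+\rho}\theta$ with $\theta\in\mathcal P$. Hence there is a difference operator
$$M_u\varphi(\lambda)=q(\lambda)^{-1}\sum_\nu P_\nu(\lambda)\varphi(\lambda+\nu),$$
with $\operatorname{End}({}^\circ\mathcal C)$-valued polynomials $P_\nu$, such that $\mathcal F(uf)=M_u\mathcal Ff$.

**Corollary 8.2.** *The operator $M_u$ maps $\mathrm{PW}_R(Z:\tau)$ into itself.*

*Proof.* Let $\varphi\in\mathrm{PW}_R(Z:\tau)$ and let $S\subset\mathfrak a_Z^*$ be finite. Apply Lemma 3.3 to the union of the sets $S+\nu$, and recall that $\sigma$ is $\Xi$-periodic. For every $k$ we obtain $f$ such that the entire function $q\sigma M_u\varphi$ agrees with $q\sigma\mathcal F(uf)$ to order $k$ on $S$.

By Krull's intersection theorem, the germs of $q\sigma M_u\varphi$ on $S$ are divisible by $q$. So $\sigma M_u\varphi$ is holomorphic at all real points. Its polar set is a union of complexified real hyperplanes, hence empty. Furthermore $\sigma M_u\varphi$ agrees with $\sigma\mathcal F(uf)$ to order $k-\deg q$ on $S$, which gives the Arthur-Campoli relations. The estimates follow from (3.1). $\square$

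Let $d$ be the order of $D$. For a polynomial $u$ and a smooth function $f$, evaluation of $D\bigl((u-u(z))^df\bigr)$ at $z$ gives
$$\sum_{j=0}^d\binom dj(-u)^{d-j}D(u^jf)=\delta f, \tag{8.3}$$
where $\delta(z)$ is $d!$ times the principal symbol of $D$ at $du_z$. The function $\delta$ is a polynomial, and it is $K$-invariant if $u$ is.

**Lemma 8.3.** *There is a $K$-invariant polynomial $u$ for which $\delta$ is nonzero on a dense subset of $Z$.*

*Proof.* The symbol of $D$ is an invariant polynomial on $\mathfrak g^*$, whose restriction to $\mathfrak j^*$ is the highest part of $\gamma(D)$. By Lemma 5.3(iii) it is nonzero at some $\eta\in\Gamma$.

Take a principal $K$-orbit in $Z$, and let $z$ be a point of it where the continuous function $a^\eta$ is maximal. Since $G=PK$ the orbit meets $Z_+$, so $z\in Z_+$. The differential of $\log a^\eta$ at $z$, viewed as a linear form on $\mathfrak g$, vanishes on $\mathfrak k+\mathfrak n$ and equals $\eta$ on $\mathfrak a$. It is thus the element $\eta$ of $\mathfrak g^*$, and the symbol of $D$ is nonzero on it.

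The slice representation at a point of a principal orbit is trivial. Hence this covector, which is conormal to the orbit, is the differential of a smooth $K$-invariant function. Approximate that function by a polynomial in the $C^1$-norm near the orbit, and average over $K$. We obtain $u$ with $\delta(z)\ne0$. The lemma follows, because $\delta$ is analytic and $K$ permutes the components of $Z$ transitively. $\square$

## 9. Proof of Theorem 3.5

Fix $u$ and $\delta$ as in Lemma 8.3, and define
$$\mathcal T\varphi=\sum_{j=0}^d\binom dj(-u)^{d-j}\,\mathcal J(M_{u^j}\varphi).$$
We choose $\eta_0$ in (5.4) off the zeros of the polynomials $q$ belonging to the operators $M_{u^j}$. Then $\mathcal T\varphi$ is a smooth $\tau$-spherical function for every $\varphi\in\mathcal S$. By (5.5) and (8.3),
$$\mathcal T\mathcal Ff=\delta f. \tag{9.1}$$
In particular $\mathcal F$ is injective.

Let $T$ be a compactly supported $V_\tau^*$-valued distribution on $Z$. By Lemma 3.1(i), both $T(\mathcal J\varphi)$ and $T(\mathcal T\varphi)$ are residual functionals of $\varphi$. They are sums of integrals over the contours $\eta_0+\nu+i\mathfrak a_Z^*$.

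Now let $\varphi\in\mathrm{PW}_R(Z:\tau)$. By Corollary 8.2 and Theorem 7.1, $\mathcal T\varphi\in C^\infty_{c(1+R)}(Z:\tau)$. We first show that $\mathcal T\varphi$ is divisible by $\delta$. If $\delta T=0$, then $T\circ\mathcal T$ vanishes on all Fourier transforms by (9.1), and Theorem 6.3 gives $T(\mathcal T\varphi)=0$. By the Hahn-Banach theorem, $\mathcal T\varphi$ lies in the closure of $\delta\,C^\infty(Z,V_\tau)$. This subspace is closed, by the division theorem for analytic functions [19, Ch. VI]. Hence
$$\mathcal T\varphi=\delta f$$
with $f$ smooth. Since $\delta$ is $K$-invariant and nonzero on a dense set, $f\in C^\infty_{c(1+R)}(Z:\tau)$.

Next let $z$ be a point with $\delta(z)\ne0$. The components of
$$\varphi'\mapsto D(\delta^{-1}\mathcal T\varphi')(z)-\mathcal J\varphi'(z)$$
are residual functionals, and they vanish on all Fourier transforms by (9.1) and (5.5). Theorem 6.3 gives $Df=\mathcal J\varphi$ on a dense set, and so everywhere. Thus $\psi=\varphi-\mathcal Ff$ lies in $\mathcal S_{\rm AC}$ and satisfies $\mathcal J\psi=0$.

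It remains to show that $\psi=0$. Consider the residual functional
$$\mathcal L(\varphi')=\int_{\eta_0+i\mathfrak a_Z^*}\bigl\langle\varphi'(\lambda),(\mathbf m\hat D\psi)(-\bar\lambda)\bigr\rangle\,d\lambda=\int_{i\mathfrak a_Z^*}\langle\varphi',\mathbf m\hat D\psi\rangle\,d\lambda,$$
where the shift of contour is justified by Lemma 5.3(ii). For $g\in C_c^\infty(Z:\tau)$ we have $\mathcal L(\mathcal Fg)=\int_Z\langle g,\mathcal J\psi\rangle\,dz=0$. By Theorem 6.3, $\mathcal L(\hat D\psi)=0$. Almost everywhere on $i\mathfrak a_Z^*$, $\mathbf m$ is positive definite and, by Lemma 5.3(iii), $\hat D$ is invertible. Hence $\psi=0$, that is, $\varphi=\mathcal Ff$.

We have shown that $\mathcal F^{-1}$ maps $\mathrm{PW}_R(Z:\tau)$ into $C^\infty_{c(1+R)}(Z:\tau)$. By Lemma 3.6 this map has a closed graph, so it is continuous. Together with that lemma, this completes the proof. $\square$

## 10. A sharp form of the support condition

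Theorem 3.5 relates type and support up to a constant factor. An exact relation is obtained from the growth over the cone $\Gamma$. For a convex and positively homogeneous function $h:\Gamma\to\mathbb R$, define the closed $K$-invariant set
$$Z(h)=\{z\in Z\mid a(kz)^\eta\le e^{h(\eta)}\text{ for all }k\in K,\ \eta\in\Gamma\}.$$
For example, if $Z=G/K$ and $h(\eta)=R|\eta|$, then $Z(h)$ is the closed ball of radius $R$.

**Theorem 10.1.** *The Fourier transform maps the space of $f\in C_c^\infty(Z:\tau)$ supported in $Z(h)$ onto the space of $\varphi\in\mathrm{PW}(Z:\tau)$ such that*
$$\sup_{\operatorname{Re}\lambda+\rho\in\Gamma}e^{-h(\operatorname{Re}\lambda+\rho)}\,|\varphi(\lambda)|<\infty. \tag{10.1}$$

In view of (2.3) this contains a support theorem for the horospherical transform. For symmetric spaces such theorems are due to Kuit [17]. The use of polynomials below follows Helgason's proof of the support theorem for the Euclidean Radon transform [13, Ch. I].

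*Proof.* If $f$ is supported in $Z(h)$, then (10.1) for $\mathcal Ff$ is immediate from (2.2).

Conversely, let $\varphi\in\mathrm{PW}(Z:\tau)$ satisfy (10.1). By Theorem 3.5, $\varphi=\mathcal Ff$ with $f\in C_c^\infty(Z:\tau)$. Fix $\eta\in\Gamma$ and a polynomial $g$ on $Z$, and put $L_g(\zeta)=\int_Za^\zeta gf\,dz$ for $\operatorname{Re}\zeta\in\Gamma$. The identity (8.1) with $\theta=g$ extends to this domain by analytic continuation. Since $h$ is homogeneous and locally Lipschitz, $h(t\eta+\nu)\le th(\eta)+C$ for bounded $\nu$ and large $t$. Hence (10.1) and (3.1) give
$$|L_g(\zeta)|\le C(1+|\zeta|)^ke^{th(\eta)},\qquad\operatorname{Re}\zeta=t\eta,$$
for large $t$, with $C$ and $k$ independent of $t$.

Let $\chi\in C_c^\infty(\mathfrak a_Z)$ be supported where $\eta\ge h(\eta)+\epsilon$, for some $\epsilon>0$, and put $\tilde\chi(\zeta)=\int\chi(Y)e^{-\zeta(Y)}dY$. Then $|\tilde\chi(\zeta)|\le C_n(1+|\zeta|)^{-n}e^{-t(h(\eta)+\epsilon)}$ for $\operatorname{Re}\zeta=t\eta$ and all $n$. Let $Y(z)$ denote the coordinate in (2.1). By Fourier inversion,
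$$\int_{Z_+}\chi(Y(z))\,g(z)f(z)\,dz=\mathrm{const}\int_{t\eta+i\mathfrak a_Z^*}\tilde\chi(\zeta)L_g(\zeta)\,d\zeta=O(e^{-t\epsilon}).$$
So the left side is zero for every polynomial $g$. As $f$ has compact support, the Weierstrass theorem gives $\chi(Y(z))f(z)=0$ on $Z_+$. Therefore $a^\eta\le e^{h(\eta)}$ on the support of $f$. This support is $K$-invariant and $\eta$ was arbitrary, so it is contained in $Z(h)$. $\square$

*Remark 10.2.* For general $Z$, the estimate (10.1) cannot replace the condition of finite type in Definition 3.4. On $\mathrm{SL}(2,\mathbb R)/N=\mathbb R^2\setminus\{0\}$ it bounds the support at infinity, but does not keep it away from the origin.
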